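\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}\newcommand{\EE}{\mathbb E}
\newcommand{\kk}{\Bbbk}\newcommand{\mm}{\mathfrak m}\newcommand{\hmm}{\widehat{\mathfrak m}}
\newcommand{\tB}{\widetilde B}\newcommand{\LP}{\mathcal{LP}}\newcommand{\hLP}{\widehat{\mathcal{LP}}}
\newcommand{\cA}{\mathcal A}\newcommand{\cU}{\mathcal U}\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}\newcommand{\fA}{\mathfrak A}
\newcommand{\pp}{\mathsf p}\newcommand{\rr}{\mathsf r}\newcommand{\IC}{\mathrm{IC}}
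\newcommand{\nil}{\mathrm{nil}}\newcommand{\inj}{\mathrm{inj}}\newcommand{\sur}{\mathrm{sur}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Triangular bases and positivity for arbitrary quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every quantum cluster algebra has a common triangular basis in the formal completion, with no assumption on green to red sequences. In the skew-symmetric case we construct such a basis from the interior cohomology of framed quiver moduli and prove that its structure constants are positive. In particular, the common triangular basis of every injective-reachable skew-symmetric quantum cluster algebra is positive.
\end{abstract}
\maketitle
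\tableofcontents

\section{Introduction}

\subsection{Background}

Fomin and Zelevinsky \cite{FZ} expected cluster monomials to be part of a canonical basis. For quantum unipotent subgroups this was proved in symmetric type by Kang, Kashiwara, Kim and Oh \cite{KKKO}, see also \cite{Q17}. Qin \cite{Q20} proved it in symmetrizable type, and McNamara \cite{McN} later gave another proof. Qin's main theorem \cite[Theorem 9.5.1]{Q20} says more: the localized and rescaled dual canonical basis is a \emph{common triangular basis}. This notion, introduced in \cite{Q17}, refers only to the cluster structure.

Common triangular bases were then constructed for most cluster algebras from Lie theory \cite{Q24} and compared with band bases for surfaces \cite{QS}. The most general result so far is due to Fei and Liu \cite[Theorems 1.1 and 2.8]{FL}. They prove that the basis exists whenever the seed is injective-reachable, that is, admits a green to red sequence.

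This leaves two questions. First, many seeds have no green to red sequence, and for them even the definition of \cite{Q17} is unavailable. Second, in symmetric type the dual canonical basis has positive structure constants. To our knowledge, positivity of common triangular bases has been proved only for special families, such as acyclic quivers \cite{KQ} and the Lie theoretic examples of \cite{Q17,Q24}. We answer both questions.

\subsection{Notions, main results and comments}

\subsubsection*{Formal triangular bases}

Without a green to red sequence, some degrees are not the degree of any pointed element of the upper cluster algebra (Example \ref{eg:333}). We therefore allow formal Laurent series. A \emph{formal common triangular basis} consists of bar-invariant pointed series $L_g$, one for each degree $g$. They are required to be triangular in every seed and to correspond to each other under mutation (Definition \ref{def:basis}).

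\subsubsection*{Interior cohomology}

Suppose that the exchange matrix $B$ is skew-symmetric, and let $Q$ be its quiver. A degree $g$ determines a framing $w$ of $Q$, with $[g_i]_+$ arrows into the vertex $i$ and $[-g_i]_+$ arrows out of it. Let $\cM(n,w)$ be the smooth moduli space of stable framed representations of dimension $n$. We impose no relations and choose no potential. Let $H_!^*$ denote the image of $H_c^*\to H^*$, and put
\begin{equation}\label{eq:L}
L_g=\sum_n\pp(n,w)X^{g+\tB n},\qquad
\pp(n,w)=\sum_i\dim H^i_!(\cM(n,w))\,v^{i-\dim\cM(n,w)}.
\end{equation}
Here the symmetrizers $d_k$ of the quantization equal $1$. In general one replaces $v$ by $v^{d_k}$ on each connected component of $Q$, see Section \ref{sec:framed}.

\subsubsection*{Main results and comments}

\begin{Thm}[Existence]\label{thm:A}
Every skew-symmetrizable quantum cluster algebra has a formal common triangular basis. Any such basis contains all quantum cluster monomials. If the seeds are injective-reachable, the basis is unique, consists of Laurent polynomials, and is the common triangular basis of the quantum upper cluster algebra.
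\end{Thm}

\begin{Thm}[Positivity]\label{thm:B}
For every skew-symmetric quantum cluster algebra, the series \eqref{eq:L}, formed in each seed, are a formal common triangular basis. Their Laurent coefficients and their structure constants belong to $\N[v^{\pm1}]$.

In particular, the common triangular basis of every injective-reachable skew-symmetric quantum cluster algebra is given by \eqref{eq:L} and is positive.
\end{Thm}

The last assertion of Theorem \ref{thm:A} recovers the existence theorem of Fei and Liu, and with it Qin's theorem (Corollary \ref{cor:dcb}). The existence statement for arbitrary seeds and Theorem \ref{thm:B} are the new results. Theorem \ref{thm:B} also expresses every skew-symmetric quantum cluster monomial through the cohomology of smooth varieties, which gives another proof of Davison's positivity theorem \cite{Dav}. A different positive basis, the quantum theta basis, was constructed by Davison and Mandel \cite{DM}.

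\begin{Rem}[Limits of the results]
Skew-symmetry cannot be dropped from Theorem \ref{thm:B}, because dual canonical bases of non-symmetric type need not be positive, see \cite[Remark 1.2.1]{Q20}. For seeds which are not injective-reachable we make no uniqueness claim, and we do not know whether our two constructions agree. We prove the positivity that a monoidal categorification would imply, but we do not construct a monoidal category.
\end{Rem}

\begin{Rem}[Main ingredients]
For Theorem \ref{thm:A} we characterize $L_g$ by a condition $L_gS=X^g+O(v^{-1})$, where $S$ is a correction of the series defining the quantum scattering diagram. This condition is suggested by the conjectures of Ambrosino and Gaiotto on spectrum generators \cite{AG,Gai}. Proposition \ref{prop:coherent} is a form of the mutation invariance of scattering diagrams \cite{KS,GHKK,DM}, which we prove in the generality needed. Fei and Liu also correct formal series to make them bar-invariant and show that this commutes with mutation. Their series are built from a green to red sequence.

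For Theorem \ref{thm:B}, the product formula follows the method of graded quiver varieties \cite{VV,Nak,KQ}, with Luna slices used as in \cite{MR}. Oriented cycles produce additional perverse sheaves, and we show that these do not contribute. Mutation invariance is then proved by comparing Euler classes. The spaces compared are variants of the spherical shuffle algebra, which Gaiotto, Grygoryev and Li \cite{GGL} proposed as a replacement for the cohomological Hall algebra with potential; the two can differ \cite{Dav25}. Related mutation formulas were conjectured in physics \cite{MPS}.
\end{Rem}

\subsection{Contents}

Section \ref{sec:basics} fixes the notation. Section \ref{sec:formal} defines formal common triangular bases, and Section \ref{sec:exist} proves Theorem \ref{thm:A}. Section \ref{sec:moduli} contains the geometric prerequisites. Theorem \ref{thm:B} is proved in Sections \ref{sec:mutation} and \ref{sec:positivity}, which do not use Section \ref{sec:exist}. Section \ref{sec:conseq} gives consequences.

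\section{Basics of cluster algebras}\label{sec:basics}

\subsection{Seeds}

We use the conventions of \cite{BZ,Q20}. Put
\[
\kk=\Z[v^{\pm1}],\quad \mm=v^{-1}\Z[v^{-1}],\quad \K=\Z((v^{-1})),\quad \hmm=v^{-1}\Z[[v^{-1}]].
\]
Let $I$ be the finite set of vertices and $J\subset I$ the unfrozen ones. A quantum seed $t$ provides a lattice $M(t)=\Z^I$ with basis $(f_i)$, an integer matrix $\tB=(b_{ik})_{i\in I,k\in J}$ with columns $y_k$, and an integral skew-symmetric form $\lambda$ such that
\[
\lambda(m,y_k)=-d_km_k\qquad(m\in M(t),\ k\in J)
\]
for some positive integers $d_k$. The $y_k$ are therefore linearly independent. The $J\times J$ part of $\tB$ is denoted by $B$.

The quantum torus $\LP(t)$ has the $\kk$-basis $X^m$, with $X^mX^{m'}=v^{\lambda(m,m')}X^{m+m'}$. The commutative product $X^m\cdot X^{m'}=X^{m+m'}$ is always marked by a dot. Write $X_i=X^{f_i}$, $Y_k=X^{y_k}$ and $Y^n=X^{\tB n}$. The bar involution inverts $v$ and fixes each $X^m$. Frozen variables are inverted in the quantum cluster algebra $\cA$ and in the upper cluster algebra $\cU=\bigcap_t\LP(t)$.

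We say that $g$ \emph{dominates} $h$, written $h\preceq_tg$, if $h\in g+\tB\N^J$. The ring $\hLP(t)$ consists of the formal sums whose support is dominated by a finite set. A series $X^g+\sum_{h\prec_tg}c_hX^h$ is \emph{$g$-pointed}. If $Z$ is $g$-pointed and $Z'$ is $g'$-pointed, put $[ZZ']=v^{-\lambda(g,g')}ZZ'$. Given one $g$-pointed series for each $g$, every element of $\hLP(t)$ has a unique expansion in these series whose index set is dominated by a finite set.

\subsection{Mutation along strings}

Let $t'=\mu_kt$. Identify $M(t')$ with $M=M(t)$ by $f'_k=-f_k+\sum_i[-b_{ik}]_+f_i$ and $f_i'=f_i$ for $i\ne k$. The form $\lambda$ and the $d_j$ are unchanged, and
\[
y_k'=-y_k,\qquad y_j'=y_j+[b_{kj}]_+y_k\quad(j\neq k).
\]
Coordinates of elements of $M$ refer to $t$. The tropical transformation from $t$ to $t'$ is
\[
\phi(g)=g+[g_k]_+y_k .
\]
The linear map $\sigma(m)=m+m_ky_k$ preserves $\lambda$, so it acts on the quantum torus.

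Put $v_k=v^{d_k}$ and
\[
E_k(z)=\prod_{s\ge0}(1+v_k^{-2s-1}z)^{-1},\qquad
\Pi_a(z)=\frac{E_k(v_k^{-a}z)}{E_k(v_k^az)}=\prod_{s=0}^{a-1}(1+v_k^{a-1-2s}z)\quad(a\geq0).
\]
The polynomial $\Pi_a$ is bar-invariant, and $\Pi_a(z)=z^a\Pi_a(z^{-1})$. Abbreviate $E=E_k(Y_k)$ and $E'=E_k(Y_k^{-1})$. For $m_k=a$ we have
\begin{equation}\label{eq:comm}
\begin{aligned}
EX^m&=X^m\cdot E_k(v_k^aY_k),& X^mE&=X^m\cdot E_k(v_k^{-a}Y_k),\\
E'X^m&=X^m\cdot E_k(v_k^{-a}Y_k^{-1}),& X^mE'&=X^m\cdot E_k(v_k^{a}Y_k^{-1}).
\end{aligned}
\end{equation}
It follows that $EX^{f_k'}E^{-1}=X^{f_k'}\cdot(1+Y_k)$. So the mutation map $\mu_k^*$ is $Z\mapsto EZE^{-1}$.

A \emph{string} is a coset of $\Z y_k$ in $M$. The coordinate $m_k$ is constant on each string. The orders $\preceq_t$ and $\preceq_{t'}$ induce the same order on strings.

\begin{Def}
A pair $Z=(Z^t,Z^{t'})$ of formal sums is \emph{matched} if both are finite on each string, both are supported on the strings dominated by finitely many strings, and $Z^t=EZ^{t'}E^{-1}$ on each string.
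\end{Def}

Matched pairs form a ring. We also use them with other coefficient rings. On a string with $m_k=a$, the matching condition says that $Z^{t'}=Z^t\cdot\Pi_a(Y_k)$ if $a\geq0$, and $Z^t=Z^{t'}\cdot\Pi_{-a}(Y_k)$ if $a\leq0$. Hence the matched pairs supported on one string have the basis
\[
\Theta_g=\begin{cases}(X^g,\ X^g\cdot\Pi_{g_k}(Y_k))&g_k\geq0,\\ (X^g\cdot\Pi_{-g_k}(Y_k),\ X^g)&g_k\leq0,\end{cases}
\]
where $g$ runs through the string. Both components are bar-invariant. The first is $g$-pointed in $t$, and the second is $\phi(g)$-pointed in $t'$. From \eqref{eq:comm} we obtain
\begin{equation}\label{eq:theta}
\Theta_g^tE=X^g\cdot E_k(v_k^{-|g_k|}Y_k),\qquad
\Theta_g^{t'}E'=X^{\phi(g)}\cdot E_k(v_k^{-|g_k|}Y_k^{-1}),
\end{equation}
and, for every matched pair $Z$,
\begin{equation}\label{eq:shear}
Z^tE=EZ^{t'},\qquad Z^{t'}E'=E'\sigma(Z^t).
\end{equation}

We will use the following remark for both $\preceq_t$ and $\preceq_{t'}$. Suppose that a subset of $M$ is finite on each string and lies on the strings dominated by finitely many strings. Then each of its elements is dominated by only finitely many others, and hence by a maximal one.

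\section{Formal common triangular bases}\label{sec:formal}

\subsection{Definition and first properties}

\begin{Def}\label{def:basis}
A \emph{formal common triangular basis} is a family $L^t_g\in\hLP(t)$, indexed by all seeds $t$ and all $g\in M(t)$, with the following properties.
\begin{enumerate}
\item[(T1)] $L_g^t$ is $g$-pointed and bar-invariant.
\item[(T2)] $L_g^t=X^g$ if $g_k\geq0$ for all $k\in J$.
\item[(T3)] For $i\in I$, we have $[X_iL^t_g]=L^t_{g+f_i}+\sum_{h\prec_tg+f_i}c_hL^t_h$ with $c_h\in\mm$.
\item[(T4)] For $t'=\mu_kt$, the pair $(L_g^t,L^{t'}_{\phi(g)})$ is matched.
\end{enumerate}
\end{Def}

In the injective-reachable case, a common triangular basis in the sense of \cite{Q17,Q20} is such a family which is also a $\kk$-basis of the algebra. Fix a formal common triangular basis for the rest of this section.

\begin{Prop}\label{prop:first}
(1) Let $Z$ be a matched pair with $Z^t\in\hLP(t)$ and $Z^{t'}\in\hLP(t')$. If $Z^t=\sum c_gL_g^t$, then $Z^{t'}=\sum c_gL^{t'}_{\phi(g)}$. In particular, the structure constants do not depend on the seed.

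(2) If $L_g^t$ is a Laurent polynomial, then it belongs to $\cU$, and its expansion in every seed is a member of the family. Every localized quantum cluster monomial is of this form.
\end{Prop}

\begin{proof}
(1) The part of $(L_g^t,L^{t'}_{\phi(g)})$ on the string of $g$ is a finite combination of pairs $\Theta_h$. Pointedness in $t$ forces $h\in g+\N y_k$, and pointedness in $t'$ forces $h\in g-\N y_k$. So this part is $\Theta_g$. Subtracting one string at a time, we write $Z=\sum c_g(L_g^t,L_{\phi(g)}^{t'})$ with finitely many nonzero $c_g$ on each string. A $\preceq_t$-maximal index $g$ lies in the support of $Z^t$. Hence the indices are dominated by a finite set, and we have found the expansion of $Z^t$. The same argument applies in $t'$.

(2) If one member of a matched pair is a Laurent polynomial, then so is the other, and they are related by $\mu_k^*$. Now use (T4) along mutation sequences, and (T2).
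\end{proof}

\subsection{The injective-reachable case}

A seed $t$ is injective-reachable if some mutation sequence leads to a seed $t[1]$ whose $c$-vectors relative to $t$ are all negative. We use sign-coherence \cite[Corollary 5.5]{GHKK}: every $c$-vector is nonzero and has entries of one sign. The next proof is a valuative version of Qin's comparison of degrees and codegrees \cite{Q19}.

\begin{Prop}\label{prop:finite}
If $t$ is injective-reachable, then the $L_g^t$ are Laurent polynomials and form the common triangular basis of $\cU$. In particular they are unique.
\end{Prop}

\begin{proof}
For a real linear form $\theta$, let $\val_\theta Z$ be the infimum of $\theta$ on the support of $Z$. Consider a matched pair on one string. The extreme exponents of $Z^t$ and $Z^{t'}$ in the direction $-y_k$ agree. Those in the direction $y_k$ are related by $\sigma$. Hence
\[
\val_\theta Z^t=\val_{\theta'}Z^{t'},\qquad\text{where }\theta'=\theta\text{ if }\theta(y_k)>0,\quad\theta'=\theta\sigma^{-1}\text{ if }\theta(y_k)<0.
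\]
If $\varepsilon$ is the sign of $\theta(y_k)$, then $\theta'(y_k')=-\theta(y_k)$ and $\theta'(y_j')=\theta(y_j)+[\varepsilon b_{kj}]_+\theta(y_k)$ for $j\ne k$. This is the mutation rule for $c$-vectors.

Start with $\theta(y_j)=1$ for all $j$, and transport $\theta$ to $s=t[1]$. At each step $\theta(y_j)$ is the sum of the entries of the $j$-th $c$-vector. So the resulting form $\theta_s$ is negative on every $y_j(s)$. Writing $g_s$ for the tropical transform of $g$, we get
\[
\theta(g)=\val_\theta L^t_g=\val_{\theta_s}L^s_{g_s}\leq\theta_s(g_s).
\]
A subset of $M(s)$ is finite if it is dominated by a finite set and $\theta_s$ is bounded below on it. Thus $L^s_{g_s}$ is a Laurent polynomial, and $L_g^t\in\cU$ by Proposition \ref{prop:first}(2).

Let $Z=\sum c_gL_g^t$ be the expansion of an element of $\cU$. On its index set $\theta(g)$ is bounded below, and hence so is $\theta_s(g_s)$. By Proposition \ref{prop:first}(1), the $g_s$ are dominated by a finite set in $s$. So the sum is finite, and the $L_g^t$ form a basis of $\cU$. They contain all cluster monomials, so they satisfy the definition of a common triangular basis. Uniqueness is \cite[Lemma 6.3.2]{Q17}: a triangular basis for $t$ is determined by the cluster monomials of $t$ and $t[1]$.
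\end{proof}

\section{Existence for arbitrary seeds}\label{sec:exist}

\subsection{Coherent systems}

\begin{Def}
A \emph{coherent system} is a family $S_t\in1+\sum_{0\neq n\in\N^J}\K Y^n$ with the following property. For $t'=\mu_kt$ there is a matched pair $C$ over $\K$, equal to $1$ plus terms on lower strings, such that $S_t=C^tE$ and $S_{t'}=C^{t'}E'$.
\end{Def}

\begin{Prop}\label{prop:coherent}
A coherent system exists.
\end{Prop}

\begin{proof}
We first work over $\Q((v^{-1}))$. Let $N=\tB\Z^J$ and $N_t^+=\tB\N^J$. Let $G$ be a series supported on $N_t^+$ with constant term $1$. For a linear form $\theta$ there is a unique factorization $G=G_+G_0G_-$ into such series, whose nonconstant terms lie in $\theta>0$, $\theta=0$ and $\theta<0$ respectively. It is found degree by degree, without division.

For $0\neq p\in N$, take $\theta=\lambda(p,\ )$ and let $\psi_p(G)$ be the coefficient of $X^p$ in $\log G_0$. It equals the coefficient of $X^p$ in $G$, plus a combination of products of several coefficients whose exponents add up to $p$. So there is a unique series $\EE_t$ with
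\[
\sum_p\psi_p(\EE_t)X^p=\sum_{j\in J}\log E_j(Y_j).
\]
We show that these series form a coherent system.

If $a,b\in\ker\theta$ and $a+b=p$, then $X^a$ and $X^b$ commute. By the Baker--Campbell--Hausdorff formula, the coefficient of $X^p$ in the logarithm is therefore additive on products of series supported on $\ker\theta$. For $p\notin\Z y_k$ we deduce
\begin{equation}\label{eq:psi}
\psi_p(GE)=\psi_p(G)\ \text{ if }\lambda(p,y_k)\leq0,\qquad
\psi_p(EG)=\psi_p(G)\ \text{ if }\lambda(p,y_k)\geq0.
\end{equation}
Indeed, for a strict inequality $E$ is absorbed by $G_-$ or $G_+$. In the case of equality, write $GE=G_+(G_0E)(E^{-1}G_-E)$, and similarly for $EG$. The same statement holds in $t'$, with $E'$ and $-y_k$.

Call $p\in N\setminus\Z y_k$ \emph{good} if $p\in N_t^+$ and $\phi(p)\in N_{t'}^+$. Each string has finitely many good points. The positive multiples of $y_j$, $j\ne k$, are good, because $\phi(y_j)=y_j'$. Consider a matched pair
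\[
C=1+\sum_{p\text{ good}}\beta_p\Theta_p .
\]
By the formula for $\Theta_p$, the series $C^t$ and $C^{t'}$ are supported on $N_t^+$, and $\sigma(C^t)$ and $C^{t'}$ are supported on $N_{t'}^+$. For $p\in N\setminus\Z y_k$, put $\Psi_p=\psi_p(C^t)$ if $p_k\geq0$, and $\Psi_p=\psi_p(C^{t'})$ if $p_k<0$. By \eqref{eq:shear} and \eqref{eq:psi},
\[
\psi_p(C^tE)=\Psi_p=\psi_{\phi(p)}(C^{t'}E').
\]
In particular $\Psi_p=0$ unless $p$ is good. For good $p$, the difference $\Psi_p-\beta_p$ depends only on the coefficients on higher strings. So we can choose the $\beta_p$ such that $\sum\Psi_pX^p=\sum_{j\neq k}\log E_j(Y_j)$. On $\Z y_k$, the series $C^tE$ and $C^{t'}E'$ agree with $E$ and $E'$. Hence $C^tE=\EE_t$ and $C^{t'}E'=\EE_{t'}$.

It remains to see that $G=\EE_t$ has coefficients in $\K$; the same then holds for $C$. Fix $p$ and factor $G$ for $\theta=\lambda(p,\ )$. Factor $G_0=G_{0+}G_{00}G_{0-}$ again, for a real linear form whose kernel on $N$ is $N\cap\Q p$. By the additivity above, $\log G_{00}=\sum_{p'\in\Q_{>0}p}\psi_{p'}(G)X^{p'}$. So $G_{00}$ is $1$ or some $E_j(Y_j)$. The coefficients of $X^p$ in $G$ and in $G_{00}$ differ by a polynomial over $\kk$ in earlier coefficients of $G$. The claim follows by induction.
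\end{proof}

\subsection{The bar-invariant correction}

Write $Z\equiv X^g$ if all coefficients of $Z-X^g$ belong to $\hmm$.

\begin{Prop}\label{prop:KL}
Let $(S_t)$ be a coherent system. For each $t$ and $g$ there is a unique bar-invariant $g$-pointed $L_g^t\in\hLP(t)$ with $L_g^tS_t\equiv X^g$. These series satisfy {\rm(T4)}.
\end{Prop}

\begin{proof}
The group $\K$ is the direct sum of $\hmm$ and the bar-invariant Laurent polynomials. The coefficients of $X^h$ in $L_g^tS_t$ and in $L_g^t$ differ by terms involving higher coefficients of $L_g^t$. This gives existence and uniqueness by descending induction.

Let $t'=\mu_kt$, and let $C$ be the matched pair in the definition of coherence. Each $\Theta_hC$ is $\Theta_h$ plus a combination of pairs $\Theta_{h'}$ on lower strings, with finitely many on each string. The same induction, one string at a time, produces a bar-invariant matched pair $\Lambda$ over $\kk$ such that
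\[
\Lambda=\Theta_g+(\text{lower strings}),\qquad \Lambda C\in\Theta_g+\sum_h\hmm\,\Theta_h.
\]
The nonconstant coefficients of $E_k(v_k^{-|a|}z)$ lie in $\hmm$. So \eqref{eq:theta} gives
\[
\Lambda^tS_t=(\Lambda C)^tE\equiv X^g,\qquad\Lambda^{t'}S_{t'}=(\Lambda C)^{t'}E'\equiv X^{\phi(g)}.
\]
Suppose that some exponent of $\Lambda^t$ is not dominated by $g$, and choose a maximal one. Its coefficient is the same in $\Lambda^t$ and in $\Lambda^tS_t$. It is thus bar-invariant and in $\hmm$, so it is zero, a contradiction. Hence $\Lambda^t$ is $g$-pointed, and $\Lambda^t=L_g^t$. In the same way $\Lambda^{t'}=L^{t'}_{\phi(g)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Proposition \ref{prop:KL} to $(\EE_t)$ with $g=0$, and call the resulting series $D_t$. The pairs $(D_t,D_{t'})$ are matched and equal $1$ on the string of $0$. So $S_t=D_t\EE_t$ is again a coherent system, and now $S_t\equiv1$.

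Let $L_g^t$ be the family attached to $(S_t)$. It satisfies (T1) and (T4). For $a\in M(t)$ we have
\[
X^aX^{g+\tB n}=v^{\lambda(a,g)-\sum_kd_ka_kn_k}X^{a+g+\tB n}.
\]
If $a_k\geq0$ for all $k\in J$, this gives $X^aS_t\equiv X^a$, which proves (T2). It also gives $[X_iL_g^t]S_t\equiv X^{g+f_i}$. Expand $[X_iL_g^t]=\sum c_hL_h^t$ and multiply by $S_t$. Descending induction shows that $c_h\in\kk\cap\hmm=\mm$ for $h\neq g+f_i$. This is (T3). The remaining assertions are Propositions \ref{prop:first} and \ref{prop:finite}.
\end{proof}

\section{Prerequisites on quiver moduli}\label{sec:moduli}

Varieties are over $\C$, and cohomology has complex coefficients.

\subsection{Contributions of the origin}

Let $\cB$ be an affine variety with a $\C^*$-action contracting it to a point $0$. For a constructible complex $F$ on $\cB$, put
\[
\rr(F)=\sum_i\rk\bigl(H^i(i_0^!F)\to H^i(i_0^*F)\bigr)\,v^i\in\N[v^{\pm1}].
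\]
This is additive on direct sums and multiplicative on external products. It is unchanged by pushforward along a finite map for which $0$ is the only preimage of $0$. For a simple perverse sheaf other than the skyscraper $\delta_0$, the stalk at $0$ lies in negative degrees and the costalk in positive degrees, so $\rr$ vanishes. Thus on a semisimple complex $\rr$ is the graded multiplicity of $\delta_0$.

Let $Z$ be smooth and $\pi:Z\to\cB$ projective and $\C^*$-equivariant. Then $\pi_*\C$ is semisimple \cite{BBD}. By contraction, its stalk at $0$ is $H^*(Z)$ and its costalk is $H_c^*(Z)$. Hence
\begin{equation}\label{eq:interior}
\rr(\pi_*\C)=\sum_i\dim H^i_!(Z)v^i,\qquad H_!^*(Z)=\ker\bigl(H^*(Z)\to H^*(Z\setminus\pi^{-1}(0))\bigr).
\end{equation}
By duality, $\dim H_!^i(Z)=\dim H_!^{2\dim Z-i}(Z)$.

We also need a version which is additive for stratifications. Consider the Grothendieck group of mixed Hodge modules on $\cB$ \cite{Sai}. Send a simple module of weight $i$ supported at $0$ to $(-v)^i$ times its dimension, and send all other simple modules to zero. For any variety $f:Z\to\cB$, let $\epsilon(Z)\in\kk$ be the image of $f_!\Q$. It has the following properties.
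\begin{itemize}
\item It is additive for stratifications of $Z$.
\item It is multiplicative for products, and unchanged by composition with finite maps as above. This holds because both operations preserve purity and strict supports.
\item It equals $\rr(f_*\C)$ if $Z$ is smooth and $f$ is projective.
\item Its degree is at most $2\dim Z$, by the previous properties and resolution of singularities.
\end{itemize}
Let $G$ be a product of general linear groups acting on $Z$ over $\cB$, and let $|G|\in\Z[v^2]$ be its order over a field with $v^2$ elements. For equidimensional $Z$, put
\[
\langle Z/G\rangle=v^{\dim G-\dim Z}\epsilon(Z)/|G|\in\K.
\]
Principal $G$-bundles are Zariski locally trivial. So for a free action with quotient variety $Z/G$, this equals $v^{-\dim Z/G}\epsilon(Z/G)$.

\subsection{Framed representations}\label{sec:framed}

For a quiver $\Gamma$ without loops, let $R_\Gamma(n)$ be the space of representations on $V=\bigoplus V_i$, $\dim V_i=n_i$. Let $G_n=\prod GL(V_i)$ and $\cM_0(n)=R_\Gamma(n)/\!/G_n$. The points of $\cM_0(n)$ are the semisimple representations, and its coordinate ring is generated by traces of oriented cycles \cite{LP}. Scaling the arrows contracts it to $0$. The preimage of $0$ consists of the nilpotent representations. The direct sum maps $\oplus$ between these quotients are equivariant and satisfy $\oplus^{-1}(0)=\{0\}$, so they are finite. The invariant $\epsilon$ is always taken over such a quotient.

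Assume until the end of Section \ref{sec:positivity} that $B$ is skew-symmetric. Let $Q$ be the quiver on $J$ with $a_{ij}=[b_{ji}]_+$ arrows from $i$ to $j$, and write $R(n)=R_Q(n)$. The Euler form $\chi(n,n')=\sum n_in_i'-\sum a_{ij}n_in_j'$ satisfies $\chi(n,n')-\chi(n',n)=n^TBn'$.

A \emph{framing} is a pair $w=(w^+,w^-)\in\N^J\times\N^J$. The quiver $Q_w$ has one more vertex $\infty$, with $w_i^+$ arrows $\infty\to i$ and $w_i^-$ arrows $i\to\infty$. Let $R(n,w)$ be its representation space with dimension $1$ at $\infty$. Thus a point is a representation $V$ of $Q$ with graded maps $W^+\to V\to W^-$, where $\dim W^\pm=w^\pm$. It is \emph{stable} if no nonzero subrepresentation of $V$ is killed by $V\to W^-$. The group $G_n$ acts freely on the stable points, and the quotient $\cM(n,w)$ is smooth. The map
\[
\pi:\cM(n,w)\to\cM_0(n,w)=R(n,w)/\!/G_n
\]
is projective \cite{King}. Put $K(n,w)=\pi_*\C[\dim\cM(n,w)]$. By \eqref{eq:interior}, the polynomial in \eqref{eq:L} is $\pp(n,w)=\rr(K(n,w))$. It is bar-invariant, and $\pp(0,w)=1$.

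The ring $H^*(\cM(n,w))$ is generated by the Chern classes of the tautological bundles $V_i$. Indeed, it is pure, because $\cM(n,w)$ is smooth and has the cohomology of the projective variety $\pi^{-1}(0)$. Restriction from $H^*_{G_n}(R(n,w))$ to the stable locus is onto the pure part.

We say that $w$ is \emph{a framing for} $g$ if $w_i^+-w_i^-=g_i$ for $i\in J$. We will see that the series \eqref{eq:L} is the same for all such $w$.

The $d_k$ are constant on each connected component of $Q$. For general $d_k$ we define $L_g$ as the commutative product of $X^g$ with one series $\sum_n\pp(n,w)Y^n$ for each component, in which $n$ is supported on the component and $v$ is replaced by $v^{d_k}$. The identities to be proved involve $\lambda$ only through
\begin{equation}\label{eq:twist}
\lambda(g+\tB n,h+\tB n')-\lambda(g,h)=\sum_kd_k\bigl(n_kh_k-g_kn'_k+n_k(Bn')_k\bigr).
\end{equation}
This is a sum over components, and a mutation affects only one component. So the general case follows from the case $d_k=1$ by substituting and multiplying. \emph{We assume $d_k=1$ in the proofs.}

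\subsection{Hall identities}

For a framing $w$ for $g$, define
\[
\fA=\sum_n\langle R(n)/G_n\rangle Y^n,\qquad\fA_g=\sum_n\langle R(n,w)/G_n\rangle X^{g+\tB n}.
\]
Fix $k\in J$. Let $R^\inj$ be the open set where $V_k\to\bigoplus_{k\to j}V_j$ is injective, and $R^\sur$ the open set where $\bigoplus_{j\to k}V_j\to V_k$ is surjective. The sums are over arrows, including framing arrows if there are any. Replacing $R$ by these sets defines $\fA^\inj,\fA^\sur,\fA_g^\inj,\fA_g^\sur$. These four series are finite on each string, and the first two equal $1$ on the string of $0$.

\begin{Lem}\label{lem:hall}
We have
\[
\fA_g=\fA L_g,\qquad \fA=E^{-1}\fA^\inj=\fA^\sur E^{-1},\qquad\fA_g=E^{-1}\fA_g^\inj=\fA_g^\sur E^{-1}.
\]
\end{Lem}

\begin{proof}
Each identity comes from a canonical subrepresentation. For the first, take the largest subrepresentation killed by $V\to W^-$; the quotient is stable. For $\inj$, take the largest subrepresentation supported at $k$. For $\sur$, take the kernel of the largest quotient supported at $k$.

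Fix the dimensions $u$ and $q$ of the subrepresentation and the quotient, including their dimensions at $\infty$. The corresponding stratum is a locally trivial bundle over a product of Grassmannians. Its fibre is a vector bundle, of rank $\sum a_{ij}q_iu_j$, over the product of the two relevant open sets of representations. Its map to the affine quotient is given by $\oplus$. So its contribution is the product of the two classes $\langle\ \rangle$ times $v^{\chi(u,q)-\chi(q,u)}$. In the framed case $a_{ij}$ and $\chi$ refer to $Q_w$. By \eqref{eq:twist}, this power of $v$ is the twist in the quantum torus when the subrepresentation is written on the left. Finally, Euler's identity gives
\[
\sum_r\langle\mathrm{pt}/GL_r\rangle Y_k^r=\sum_r\frac{v^{-r^2}Y_k^r}{(1-v^{-2})\cdots(1-v^{-2r})}=E^{-1}.\qedhere
\]
\end{proof}

\section{Mutation invariance}\label{sec:mutation}

\subsection{Classes supported on nilpotent representations}

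Let $\Gamma$ be a quiver without loops and $G=G_n$. Let $P$ be a connected smooth projective $G$-variety, and let $Z$ be the total space of a $G$-subbundle of $P\times R_\Gamma(n)$. Write $Z^\nil$ for the preimage of $0\in\cM_0(n)$, and put
\[
H_!(Z/G)=\ker\bigl(H_G^*(Z)\to H_G^*(Z\setminus Z^\nil)\bigr)\subset H^*_G(Z)=H_G^*(P).
\]

\begin{Lem}\label{lem:nil}
(1) We have $\langle Z/G\rangle=\sum_i\dim H_!^i(Z/G)\,v^{\dim Z-\dim G-i}$.

(2) Let $\widetilde Z\to Z$ be a projective $G$-map from a smooth variety, with image $Z^\nil$. Then $H_!(Z/G)$ is the image of the Gysin map $H_G^*(\widetilde Z)\to H_G^*(Z)$.
\end{Lem}

\begin{proof}
Let $Z_r$ be the quotient by $G$ of the stable part of $Z\times\bigoplus_i\Hom(V_i,\C^r)$, where the second factor is an outgoing framing. Such a framing adds no invariants. So $Z_r$ is smooth and projective over $\cM_0(n)$. A framing is stable whenever it is injective. Hence the codimension of the unstable part in each fibre over $Z$ tends to infinity with $r$.

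It follows that in any fixed degree, and for large $r$, we have $H^*(Z_r)=H_G^*(Z)$. The same holds for $Z\setminus Z^\nil$ and for $\widetilde Z$. By \eqref{eq:interior}, $H_!^*(Z_r)=H_!(Z/G)$ in this range. By the degree bound for $\epsilon$, the series $v^{-2r\sum n_i}\epsilon(Z_r)$ converge in $\K$ to $\epsilon(Z)/|G|$. Since $\epsilon(Z_r)=\sum_i\dim H^i_!(Z_r)v^{2\dim Z_r-i}$, this proves (1).

For (2), we use \cite[Corollaire 8.2.8]{Del}. It states that if a smooth projective variety maps onto a closed subset of a smooth projective variety, then the Gysin image consists of all classes supported on that subset. Apply it to $\widetilde Z_r$ and a smooth compactification of $Z_r$, and restrict to $Z_r$.
\end{proof}

Let $\mathrm{Fl}$ be the variety of complete flags $F_1\subset\dots\subset F_l=V$ of graded subspaces. It is a disjoint union of flag varieties of $G$. Let $R$ be a sum of spaces $\Hom(V_i,V_j)$ with $i\neq j$. The elements preserving the flag form a subbundle $R^F$ on $\mathrm{Fl}$. Put $\nu(R)=\eu(R/R^F)$, the equivariant Euler class. It is multiplicative in $R$. For such a space $D$, the trace pairing identifies $(D^*)^F$ with the annihilator of $D^F$. Thus, on each component of $\mathrm{Fl}$,
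\begin{equation}\label{eq:pair}
\nu(D\oplus D^*)=\pm\eu(D).
\end{equation}

\begin{Lem}\label{lem:2cycle}
The series $\langle R_\Gamma(n)/G_n\rangle$ is unchanged when a $2$-cycle is added to $\Gamma$. Consequently $\fA_g$ and $L_g$ do not depend on the choice of a framing for $g$.
\end{Lem}

\begin{proof}
The total space of $R^F$ maps onto the nilpotent locus of $R=R_\Gamma(n)$. By Lemma \ref{lem:nil}(2), $H_!(R/G)$ consists of the integrals over $\mathrm{Fl}$ of the multiples of $\nu(R)$. By \eqref{eq:pair},
\[
H_!((R\oplus D\oplus D^*)/G)=\eu(D)\,H_!(R/G).
\]
The class $\eu(D)$ is a nonzero polynomial of cohomological degree $2\dim D$. Lemma \ref{lem:nil}(1) gives the first assertion. Apply it to $Q_w$, where the group $GL_1$ at $\infty$ contributes a constant factor, and use $L_g=\fA^{-1}\fA_g$.
\end{proof}

\subsection{Comparison of adjacent quivers}

\begin{Prop}\label{prop:mutation}
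Let $\Gamma$ have no loops or $2$-cycles, and let $\Gamma'=\mu_k\Gamma$. Let $n,n'$ be dimension vectors with $n_j'=n_j$ for $j\neq k$ and $n_k+n_k'=\sum_{k\to j}n_j$, the sum being over arrows of $\Gamma$. Then
\[
\langle R^\inj_\Gamma(n)/G_n\rangle=\langle R^\sur_{\Gamma'}(n')/G_{n'}\rangle.
\]
\end{Prop}

\begin{proof}
We prove the inequality $\leq$ coefficientwise. Applied to the opposite quiver of $\Gamma'$, it gives the reverse inequality after transposing all maps.

\emph{Step 1: two bundles on one Grassmannian.} Put $G=\prod_{j\ne k}GL(V_j)$, $A=\bigoplus_{j\to k}V_j$ and $C=\bigoplus_{k\to j}V_j$, using the arrows of $\Gamma$. No vertex occurs in both $A$ and $C$. Let $R_0$ and $R_0'$ be the spaces of arrows of $\Gamma$ and $\Gamma'$ not incident to $k$. By the definition of quiver mutation,
\begin{equation}\label{eq:cancel}
R_0\oplus\Hom(A,C)\simeq R_0'\oplus D\oplus D^*,
\end{equation}
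where $D$ contains one arrow from each cancelled $2$-cycle.

Let $P$ be the Grassmannian of $n_k$-dimensional subspaces $U\subset C$. Dividing by the general linear group at $k$, the two open sets become the vector bundles
\[
Z=R_0\oplus\Hom(A,U),\qquad Z'=R_0'\oplus\Hom(C/U,A)
\]
on $P$. They are subbundles of the trivial bundles $R_0\oplus\Hom(A,C)$ and $R_0'\oplus\Hom(C,A)$. These are representation spaces of quivers without loops, in which $k$ is replaced by the paths of length two through it. The old affine quotients are closed subvarieties of the new ones, because their coordinate rings are generated by traces of cycles. So we must show that $\langle Z/G\rangle\leq\langle Z'/G\rangle$, and Lemma \ref{lem:nil} applies to both sides.

\emph{Step 2: generators.} A flag $F$ in $\bigoplus_{j\neq k}V_j$ induces filtrations $A_s$ of $A$ and $C_s$ of $C$. Put $\bar A_s=A_s/A_{s-1}$. Let $\widetilde P$ consist of a flag $F$ and subspaces $U_1\subset\dots\subset U_l=U$ with $U_s\subset C_s$ and $\dim U=n_k$. Each component is a tower of Grassmann bundles over a flag variety, so it is smooth and projective. Let $\rho:\widetilde P\to P$ be the projection.

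Let $\widetilde Z\subset\rho^*Z$ be the subbundle of pairs $(x,f)$ such that $x$ preserves $F$ and $f(A_s)\subset U_s$ for all $s$. Its image in $Z$ is contained in $Z^\nil$. Conversely, a nilpotent pair preserves some flag, and we may take $U_s=U\cap C_s$. By Lemma \ref{lem:nil}(2), $H_!(Z/G)$ is spanned by the classes
\[
\xi=\rho_*\Bigl(\gamma\,\nu(R_0)\prod_s\eu\Hom(\bar A_s,U/U_s)\Bigr),
\]
where $\gamma$ is an equivariant class on one component of $\widetilde P$.

\emph{Step 3: an identity of Euler classes.} The bundle $C/U_s$ is an extension of $C/U$ by $U/U_s$, and also of $C/C_s$ by $C_s/U_s$. Moreover $\prod_s\eu\Hom(\bar A_s,C/C_s)=\nu(\Hom(A,C))$. Using \eqref{eq:cancel} and \eqref{eq:pair}, we obtain
\begin{align*}
\eu\Hom(A,C/U)\,\xi&=\rho_*\Bigl(\gamma\,\nu(R_0)\,\nu(\Hom(A,C))\prod_s\eu\Hom(\bar A_s,C_s/U_s)\Bigr)\\
&=\pm\eu(D)\,\rho_*(\gamma\,\eta),\qquad\text{where }\eta=\nu(R_0')\prod_s\eu\Hom(C_s/U_s,\bar A_s).
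\end{align*}

We claim that $\rho_*(\gamma\eta)\in H_!(Z'/G)$. Work on the total space $\rho^*Z'$, with coordinates $(x',f')$. The class $\nu(R_0')$ is the Euler class of a bundle with a section that vanishes exactly where $x'$ preserves $F$. The map $f'$ kills $U$, so it gives a section of $\Hom(C_l/U_l,\bar A_l)$. On its zero locus $f'(C_l)\subset A_{l-1}$, so there $f'$ gives a section of $\Hom(C_{l-1}/U_{l-1},\bar A_{l-1})$. Continue in this way.

The Euler class of a bundle with a section is represented on the zero locus, whether or not the section is regular \cite[\S14.1]{Ful}. Applying this successively, $\eta$ is supported on the set where $x'$ preserves $F$ and $f'(C_s)\subset A_{s-1}$ for all $s$. This set maps into $Z'^{\,\nil}$, and the claim follows. We have shown that
\[
\eu\Hom(A,C/U)\,H_!(Z/G)\subset\eu(D)\,H_!(Z'/G)\qquad\text{in }H_G^*(P).
\]

\emph{Step 4: degrees.} Neither Euler class is a zero divisor. Indeed, $H_G^*(P)$ embeds in the equivariant cohomology of the fixed locus of a maximal torus. Neither bundle has a zero weight there, since $A$ and $C$ involve different vertices and $D$ contains no loop. Hence $\dim H_!^i(Z/G)\leq\dim H_!^{i+\delta}(Z'/G)$, where
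\[
\delta=2\rk\Hom(A,C/U)-2\dim D=\dim Z'-\dim Z
\]
by \eqref{eq:cancel}. Lemma \ref{lem:nil}(1) now gives the inequality.
\end{proof}

\begin{Thm}[Mutation invariance]\label{thm:T4}
The series \eqref{eq:L} satisfy {\rm(T4)}.
\end{Thm}

\begin{proof}
Let $t'=\mu_kt$, and let $Q'$ be its quiver. Take the framing $w^\pm_i=[\pm g_i]_+$, so that $Q_w$ has no $2$-cycles. The tropical transformation is matrix mutation applied to the additional column $g$. So $\mu_k(Q_w)=Q'_{w'}$, where $w'$ is the analogous framing for $\phi(g)$ in the coordinates of $t'$.

Apply Proposition \ref{prop:mutation} to $\Gamma=Q'_{w'}$ and $\Gamma'=Q_w$. The dimension vectors are related by $n_k+n_k'=[g_k]_++\sum_j[b_{kj}]_+n_j$ and $n_j=n_j'$ for $j\neq k$. This says exactly that $g+\sum n_jy_j=\phi(g)+\sum n_j'y_j'$. Therefore
\[
\fA_g^\sur(t)=\fA^\inj_{\phi(g)}(t'),\qquad\text{and likewise}\qquad\fA^\sur(t)=\fA^\inj(t').
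\]
By Lemma \ref{lem:hall}, in every seed $L_g=(\fA^\inj)^{-1}\fA_g^\inj$, which is finite on each string. The same lemma gives
\[
L_g^t=E\,\fA^\sur(t)^{-1}\fA_g^\sur(t)\,E^{-1}=E\,L^{t'}_{\phi(g)}\,E^{-1}.\qedhere
\]
\end{proof}

\section{Positivity}\label{sec:positivity}

\subsection{The summands of $K(n,w)$}

Let $\cM^{\rm reg}(m,w)\subset\cM_0(m,w)$ be the open set of simple representations of $Q_w$. If it is nonempty, let $\IC_m$ be the intersection complex of $\cM_0(m,w)$ with constant coefficients; otherwise put $\IC_m=0$. For $m\leq n$, we push $\IC_m$ forward to $\cM_0(n,w)$ by adding copies of the vertex simples $S_i$. Note that $\IC_0=\delta_0$.

\begin{Lem}\label{lem:decomp}
Let $w$ be a framing for $g$. Then
\[
K(n,w)\simeq K'\oplus\bigoplus_{m\leq n}\IC_m\otimes H_m.
\]
For $\IC_m\ne0$, the graded space $H_m$ has Poincar\'e polynomial $\pp(n-m,w(m))$, where $w(m)$ is a framing for $g+\tB m$. The complex $K'$ is a sum of shifts of complexes $\oplus_*(F_1\boxtimes F_2)$, where $F_1$ lives on some $\cM_0(m,w)$ and $F_2\neq\delta_0$ is a simple perverse sheaf on $\cM_0(n-m)$.
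\end{Lem}

\begin{proof}
Stratify $\cM_0(n,w)$ by the dimensions and multiplicities of the simple summands. The strata are smooth and irreducible \cite{LP}. Let $x$ be a point with stabilizer $H$. The normal space to its closed orbit is $\mathcal N=\Ext^1_{Q_w}(x,x)$. Luna's slice theorem \cite{Luna} identifies $\pi$, \'etale locally near $x$, with the map to $\mathcal N/\!/H$ from the GIT quotient of $\mathcal N$ for the restricted character. The stratum of $x$ corresponds to $\mathcal N^H$. Since $\mathcal N^H$ splits off as a factor, the cohomology sheaves of $K(n,w)$ are locally constant on the strata. So each simple summand is the intersection complex of an irreducible local system on a stratum $\mathsf S$.

Exactly one simple summand $V^\infty$ of $x$ is nonzero at $\infty$. Let $m$ be its dimension on $J$. The finite map $\oplus$ identifies $\mathsf S$ with $\cM^{\rm reg}(m,w)\times\mathsf S'$, where $\mathsf S'$ is a stratum of $\cM_0(n-m)$, and this product is the full preimage of $\mathsf S$. An irreducible complex local system on a product is an external product. Finite pushforward commutes with intermediate extension. So the summand has the form $\oplus_*(F_1\boxtimes F_2)$, where $F_2$ has support $\overline{\mathsf S'}$. If $\mathsf S'\neq\{0\}$, we put it in $K'$.

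Suppose that $\mathsf S'=\{0\}$, so $x=V^\infty\oplus\bigoplus S_i^{n_i-m_i}$ and $H=G_{n-m}$. Then $\mathcal N=\mathcal N^H\oplus R(n-m,w(m))$, where the Euler form gives
\begin{align*}
w(m)^+_i&=\dim\Ext^1(V^\infty,S_i)=w_i^+-m_i+\textstyle\sum_ja_{ji}m_j,\\
w(m)^-_i&=\dim\Ext^1(S_i,V^\infty)=w_i^--m_i+\textstyle\sum_ja_{ij}m_j.
\end{align*}
The difference is $g_i+(Bm)_i$, as required. The determinant character restricts to the determinant. So near $x$, the complex $K(n,w)$ is the external product of $\C_{\mathsf S}[\dim\mathsf S]$ and $K(n-m,w(m))$. The local systems of the summands with support $\overline{\mathsf S}$ thus have total graded rank $\pp(n-m,w(m))$.

These local systems are constant. Indeed, they are summands of the cohomology sheaves of $K(n,w)$ on $\mathsf S$, whose stalk is $H^*(\pi^{-1}(x))=H^*(\cM(n-m,w(m)))$. This ring is generated by tautological classes. The tautological bundles of $\cM(n,w)$ restrict to those of the slice plus trivial bundles. So every class in the stalk comes from $H^*(\cM(n,w))$.
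\end{proof}

\subsection{Multiplication}

Let $w_1,w_2$ be framings for $g_1,g_2$. Put $w=w_1+w_2$ and $g=g_1+g_2$. Let $T=\C^*$ act on $W^\pm=W_1^\pm\oplus W_2^\pm$ with weight $1$ on $W_1^\pm$ and weight $0$ on $W_2^\pm$. Let $\cM_0^+\subset\cM_0(n,w)$ be the closed set of points $x$ for which $\kappa(x)=\lim_{\tau\to0}\tau x$ exists. Define
\[
\Res F=\kappa_!(F|_{\cM_0^+}).
\]
By base change, this commutes with pushforward along finite equivariant maps. In particular $c_m=\rr(\Res\IC_m)\in\N[v^{\pm1}]$ does not depend on $n$, and $c_0=1$.

\begin{Thm}[Product formula]\label{thm:product}
We have
\[
[L_{g_1}L_{g_2}]=\sum_{m\in\N^J}c_mL_{g+\tB m}.
\]
If $w_1^-=0$, then $c_m\in v^{-1}\N[v^{-1}]$ for all $m\neq0$.
\end{Thm}

\begin{proof}
We compute $\rr(\Res K(n,w))$ in two ways.

At a $T$-fixed point of $\cM(n,w)$, the space $V$ is graded compatibly with the framing. By stability only the weights $0$ and $1$ occur. So the fixed locus is
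\[
\bigsqcup_{n_1+n_2=n}\cM(n_1,w_1)\times\cM(n_2,w_2).
\]
The normal bundle has weights $1$ and $-1$, with respective ranks
\[
r_+=w_2^+\cdot n_1+w_1^-\cdot n_2-\chi(n_2,n_1),\qquad r_-=w_1^+\cdot n_2+w_2^-\cdot n_1-\chi(n_1,n_2).
\]
By \eqref{eq:twist}, $r_+-r_-=\lambda(g_1+\tB n_1,g_2+\tB n_2)-\lambda(g_1,g_2)$.

Since $\pi$ is projective, $\pi^{-1}(\cM_0^+)$ is the union of the attracting sets of the fixed components. These are affine bundles of rank $r_+$, and they can be ordered so that the partial unions are closed \cite{BB}. The direct images with compact support of their constant sheaves under $\kappa\pi$ are all pure of weight zero. Hence the connecting morphisms vanish, as in \cite[8.1.6]{Lus}, and
\[
\Res K(n,w)\simeq\bigoplus_{n_1+n_2=n}\oplus_*\bigl(K(n_1,w_1)\boxtimes K(n_2,w_2)\bigr)[r_--r_+].
\]
Thus $\rr(\Res K(n,w))$ is the coefficient of $X^{g+\tB n}$ in $[L_{g_1}L_{g_2}]$.

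Now use Lemma \ref{lem:decomp}. The torus acts trivially on $\cM_0(n-m)$. So the summands of $K'$ contribute
\[
\rr\bigl(\Res\oplus_*(F_1\boxtimes F_2)\bigr)=\rr(\Res F_1)\,\rr(F_2)=0.
\]
Therefore $\rr(\Res K(n,w))=\sum_mc_m\,\pp(n-m,w(m))$. By Lemma \ref{lem:2cycle}, the polynomial $\pp(n-m,w(m))$ is the coefficient of $X^{g+\tB n}$ in $L_{g+\tB m}$. This proves the formula.

The coordinates on $\cM_0(n,w)$ are traces of cycles of $Q$ and matrix entries of paths from $W^+$ to $W^-$. If $W_1^-=0$, each of them is multiplied by $1$ or $\tau^{-1}$ under $\tau\in T$. So $\cM_0^+$ is the fixed locus, and $\Res$ is ordinary restriction. Then $c_m$ is bounded coefficientwise by the Poincar\'e polynomial of the stalk of $\IC_m$ at $0$. For $m\neq0$, this stalk lies in negative degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We saw (T1) in Section \ref{sec:framed}. If $w^-=0$, there are no stable points for $n\neq0$, which gives (T2). Property (T3) is Theorem \ref{thm:product} with $g_1=f_i$, and (T4) is Theorem \ref{thm:T4}. The Laurent coefficients are positive by definition, and the structure constants are positive by Theorem \ref{thm:product}. The last assertion follows from Proposition \ref{prop:finite}.
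\end{proof}

\section{Consequences}\label{sec:conseq}

\subsection{Dual canonical bases and cluster monomials}

\begin{Cor}\label{cor:dcb}
For a quantum unipotent subgroup of any symmetrizable type, the localized and rescaled dual canonical basis is the basis of Theorem \ref{thm:A}. In symmetric type, its Laurent expansion in every seed is given by \eqref{eq:L}.
\end{Cor}

\begin{proof}
The initial seed is injective-reachable, and the localized and rescaled dual canonical basis is a triangular basis for this one seed \cite[Section 8.2, Proposition 9.3.1 and Theorem 9.3.2]{Q20}. Triangular bases for a given seed are unique. Now apply Theorems \ref{thm:A} and \ref{thm:B}.
\end{proof}

The first assertion is Qin's theorem. This deduction does not use the twist automorphism.

\begin{Cor}
Let $B$ be any skew-symmetric matrix.

(1) The quantum cluster monomial of degree $g$ is given by \eqref{eq:L}.

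(2) The series \eqref{eq:L} which are Laurent polynomials form a basis of an algebra lying between $\cA$ and $\cU$. This basis is independent of the seed, is triangular in every seed, and has positive structure constants.
\end{Cor}

\begin{proof}
Part (1) follows from Theorem \ref{thm:B} and Proposition \ref{prop:first}(2). For (2), there is no cancellation in $L_gL_h=\sum c_pL_p$, since all coefficients are positive. If the left side is a Laurent polynomial, then the sum is finite and every $L_p$ occurring in it is a Laurent polynomial. Proposition \ref{prop:first} gives the rest.
\end{proof}

\subsection{Examples}

\begin{Eg}
Let $Q$ be the cycle $1\to2\to3\to1$, with $d_k=1$, and let $g=-f_1$. There is one nonempty moduli space for each total dimension $l$, namely an affine space of dimension $\lfloor l/3\rfloor$. Its interior cohomology vanishes for $l\geq3$. So \eqref{eq:L} is the cluster variable $X^{g}\cdot(1+Y_1+Y_1\cdot Y_3)$. Passing to interior cohomology has the effect usually obtained from the relations of the Jacobian algebra.
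\end{Eg}

\begin{Eg}[Formal series are necessary]\label{eg:333}
Let $J=\{1,2,3\}$ and $b_{12}=b_{23}=b_{31}=3$, with any compatible coefficients; compare \cite{Spe}. Suppose that $Z\in\cU$ is $g$-pointed. The columns of $B$ have sum zero, so $m_1+m_2+m_3=g_1+g_2+g_3$ for every exponent $m$ of $Z$.

Let $-a$ be the least value of an unfrozen coordinate on the support, attained by the $k$-th coordinate. If $a\leq0$, the sum above is nonnegative. If $a>0$, the corresponding string of $Z$ is divisible by $\Pi_a(Y_k)$. It therefore contains exponents $m$ and $m+ry_k$ with $r\geq a$. The unfrozen coordinates of $m+ry_k$ are, in some order, at least $2a$, $-a$ and $-a$. So the sum is again nonnegative.

Hence $\cU$ has no $g$-pointed element when $g_1+g_2+g_3<0$. For these degrees, $L_g$ is an infinite series.
\end{Eg}

\end{document}
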